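\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\pf}{\noindent{\bf Proof}: }
\newcommand{\gap}{\par\medskip}

\begin{document}
\title{Amenable cocompact subgroups of type I groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a locally compact group whose reduced $C^*$-algebra is of
type I has a closed amenable subgroup with compact quotient. This proves
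the type I conjecture of Caprace, Kalantar and Monod. Such a group
therefore has a transitive action on a compact space with the
approximation property of Exel and Ng, and in particular it is exact.
For totally disconnected groups, we characterise the existence of an
amenable cocompact subgroup by means of a single Hecke algebra, and we
show that it makes the boundary representation irreducible.
\end{abstract}
\gap
\noindent{\small 2020 Mathematics Subject Classification: 22D25; 22D10;
43A07; 46L55}

\setcounter{section}{-1}
\section{Introduction}

In \cite{EN}, Exel and Ng defined the approximation property for
$C^*$-algebraic bundles over locally compact groups. They proved that it
makes the full and the reduced cross-sectional algebras equal and that,
for an action on a nuclear $C^*$-algebra, it makes the crossed product
nuclear. Their proposal that it is the right notion of amenable action
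has since been confirmed (\cite{BEW}, \cite{OS}). Over a discrete group
one can also argue in the opposite direction: a bundle whose reduced
cross-sectional algebra is nuclear has the approximation property
(\cite{ABF}, \cite{BEW}). This extends Lance's theorem \cite{La} on group
$C^*$-algebras. Over non-discrete groups the converse already fails for
the trivial line bundle, since $C^*(SL_2(\mathbb{R}))$ is even of type I.
One is left with the question of how much amenability is imposed on a
group by the structure of its $C^*$-algebra.
\gap

The group $SL_2(\mathbb{R})$ does have an amenable closed subgroup with
compact quotient, as do all reductive groups over local fields. Caprace,
Kalantar and Monod conjectured in \cite{CKM} that every second countable
locally compact group of type I has such a subgroup. For discrete groups
this follows from Thoma's theorem \cite{Th}. After work of Houdayer and
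Raum \cite{HR} on groups acting on trees, the conjecture was proved in
\cite{CKM} for hyperbolic groups with a uniform lattice, and by
M.~Glasner \cite{MG} for unimodular hyperbolic groups. Monod \cite{Mo}
had obtained the same conclusion for groups that admit a Gelfand pair.
The aim of this paper is to prove the conjecture in general (Theorem
\ref{main}). We need no countability assumption, and only the reduced
$C^*$-algebra has to be of type I.
\gap

The first section collects some facts on type I algebras, on the
Furstenberg boundary and on the Hecke algebra of a compact open subgroup.
The Hecke algebra contains a cone, formed by the positive measures, and
this cone carries the whole argument.
\gap

In section 2, we study the representations of the Hecke algebra that are
isometric on the cone. The model is Herz's majorisation principle
\cite{He}. We pass to a smallest such quotient and apply an argument of
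Perron--Frobenius type to it. Under the type I assumption, this produces a
state that computes the norm on the cone up to a constant factor. The
state takes the place of Harish-Chandra's $\Xi$-function.
\gap

In section 3, we use this state to twist the translation action on the
uniformly continuous functions on the group. We construct a
quasi-invariant mean and, from it, a compact space on which the compact
open subgroup has finitely many orbits. The main theorem follows. The
twisting is a form of Doob's transform, and it was suggested by the theory
of amenable dimension functions on fusion algebras (\cite{HI}, \cite{HY},
\cite{NY}). The use of an idempotent positive map is borrowed from
Hamana's construction of injective envelopes \cite{Ha}. No result of these
four papers is needed.
\gap

The final section has two parts. The first returns to the approximation
property. It includes examples showing that ``type I'' cannot be weakened
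to ``nuclear'', and that the trivial line bundle cannot be replaced by an
arbitrary one. The second deals with boundary representations and
hyperbolic groups.

\section{Preliminary results}

We write $G$ for a locally compact group with a left Haar measure,
$\lambda$ for its left regular representation and $C^*_r(G)$ for its
reduced $C^*$-algebra. Subgroups are closed, and a subgroup $P$ is
{\it cocompact} if $G/P$ is compact. Ideals are closed and two-sided.
Inner products are linear in the first variable.
\gap

A $C^*$-algebra is of {\it type I} if each of its non-zero quotients has
a non-zero commutative hereditary subalgebra \cite[6.1.1]{Pe}. This
property passes to subalgebras and quotients \cite[6.2.9]{Pe}. The group
$G$ is of type I if $C^*(G)$ is, and then $C^*_r(G)$ is of type I as well.
The next lemma is well known.

\begin{lemma}\label{prime}
A non-zero prime $C^*$-algebra $D$ of type I has a faithful representation
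whose image contains the compact operators.
\end{lemma}
\pf A non-zero commutative hereditary subalgebra of $D$ is prime. It is
therefore spanned by a projection $f$ with $fDf=\mathbb{C}f$. The ideal
generated by $f$ acts on the Hilbert space $Df$ as the algebra of compact
operators. This ideal is essential because $D$ is prime, so $D$ acts
faithfully on $Df$.
\gap

A compact $G$-space is a non-empty compact Hausdorff space with a jointly
continuous action, and a {\it $G$-map} is a continuous equivariant map. A
compact $G$-space $X$ is a {\it boundary} if the closure of every orbit in
$\Prob(X)$ contains all the Dirac measures. Boundaries are minimal. There
is a boundary $\partial G$, the {\it Furstenberg boundary}, that admits a
$G$-map onto every other one. We use the following two properties (see
\cite[\S4]{Fu} or \cite[Chapter III]{Gl}).
\begin{enumerate}
\item[(B1)] For every compact $G$-space $Y$ there is a $G$-map
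$\partial G\to\Prob(Y)$.
\item[(B2)] The only $G$-map $\partial G\to\Prob(\partial G)$ is
$x\mapsto\delta_x$.
\end{enumerate}

\begin{lemma}\label{boundary}
Let $Z$ be a compact $G$-space that admits a $G$-map to
$\Prob(\partial G)$. Suppose that a compact subgroup $K$ has $n<\infty$
orbits on $Z$. Then $K$ has at most $n$ orbits on $\partial G$, and
$\partial G\cong G/P$ for an amenable cocompact subgroup $P$.
\end{lemma}
\pf The image of $Z$ in $\Prob(\partial G)$ is closed and invariant, so it
contains all the Dirac measures. Hence $\partial G$ is an equivariant image
of an invariant subset of $Z$, and it has at most $n$ orbits under $K$.
Every $G$-orbit in $\partial G$ is then a finite union of compact sets. By
minimality, $G$ is transitive on $\partial G$. If $P$ is a stabiliser,
then $G$ is a finite union of double cosets $KgP$. Thus $G/P$ is compact,
and the orbit map $G/P\to\partial G$ is a homeomorphism.

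Let $Q$ be a compact $P$-space. Let $Y$ be the quotient of $G\times Q$ by
the relation $(gs,y)\sim(g,sy)$, where $s\in P$. It is a compact $G$-space
with a $G$-map onto $G/P$, and its fibre over the base point is the
$P$-space $Q$. By (B1) there is a $G$-map $G/P\to\Prob(Y)$. By (B2), its
composition with $\Prob(Y)\to\Prob(G/P)$ sends the base point to its Dirac
measure. The image of the base point in $\Prob(Y)$ is therefore a
$P$-invariant probability measure on $Q$. As $Q$ was arbitrary, $P$ is
amenable.
\gap

From here until the end of the proof of Theorem \ref{td}, {\it the group
$G$ is totally disconnected and $K$ is a compact open subgroup of measure
one}. We do not assume that $G$ is unimodular. The operator
$p=\lambda(1_K)$ is the projection onto the left $K$-invariant functions
in $L^2(G)$. The {\it Hecke algebra}
$$A_K=p\,C^*_r(G)\,p$$
is a $C^*$-algebra with unit $1=p$. It is the closed linear span of the
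elements
$$b_g=p\lambda_gp\qquad(g\in G).$$
These are non-zero and depend only on the double coset $KgK$. Let $\PP$
be the cone of finite linear combinations of the $b_g$ with non-negative
coefficients. Its elements are exactly the operators $\lambda(\nu)$, where
$\nu$ is a compactly supported positive measure that is $K$-invariant on
both sides. We identify $a\in\PP$ with this measure, and write $da(g)$ in
integrals. Products correspond to convolution and adjoints to inversion,
so $\PP$ is closed under both. Note that an element of $\PP$ need not be
a positive operator. Finally, let $\tau$ be the state
$\tau(a)=\langle a1_K,1_K\rangle$ of $A_K$.

\begin{lemma}\label{cone}
Let $a,a'\in\PP$.
\par\noindent(a) $\|a\|\leq\|a+a'\|$.
\par\noindent(b) If $a=a^*$, then $\|a\|$ is the supremum of
$\langle a\zeta,\zeta\rangle$ over the non-negative, compactly supported,
left $K$-invariant unit vectors $\zeta\in L^2(G)$.
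\par\noindent(c) $\tau(a)\geq0$ and $a-\tau(a)1\in\PP$. Hence
$\omega(a)\geq\tau(a)\omega(1)$ for every linear functional $\omega$ on
$A_K$ that is non-negative on $\PP$.
\par\noindent(d) $\tau(c^n)^{1/n}\to\|c\|$ for every positive operator
$c\in A_K$.
\end{lemma}
\pf Parts (a) and (b) follow from the pointwise inequalities
$|a\zeta|\leq a|\zeta|\leq(a+a')|\zeta|$. For (c), note that $b_g=1$ when
$g\in K$ and that $\tau(b_g)=0$ otherwise. The algebra $A_K$ commutes with
right translations, and the right translates of $1_K$ span a dense
subspace of $pL^2(G)$. So $\tau$ is faithful. The spectral measure of $c$
with respect to $\tau$ then has $\|c\|$ in its support, which gives (d).

\section{Representations that are isometric on the cone}

In this section, we look for the smallest quotients of $A_K$ that still
determine the norms of positive measures. When $G$ is amenable, the
trivial representation gives one of them. In general such a quotient is
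prime, and this is what brings the type I assumption into play.

\begin{definition}
An ideal $J$ of $A_K$ is {\rm negligible} if $\|a+J\|=\|a\|$ for all
$a\in\PP$. A representation of $A_K$ is {\rm isometric on $\PP$} if its
kernel is negligible.
\end{definition}

\begin{example}\label{herz}
\rm (a) Suppose that a state $\omega$ vanishes on $J$ and is non-negative
on $\PP$. For $a\in\PP$, Lemma \ref{cone}(c) gives
$$\|a+J\|^{2n}\geq\omega((a^*a)^n)\geq\tau((a^*a)^n).$$
So $J$ is negligible by Lemma \ref{cone}(d).
\par\noindent
(b) Let $P$ be an amenable cocompact subgroup. Give $G/P$ a
quasi-invariant probability measure that is $K$-invariant. As $P$ is
amenable, the quasi-regular representation $\pi$ on $L^2(G/P)$ is weakly
contained in $\lambda$. It therefore defines a representation $\pi^K$ of
$A_K$ on the $K$-fixed vectors. The $K$-orbits in $G/P$ are open, so there
are finitely many of them, and their number is the dimension of $\pi^K$.
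Since $\langle\pi(g)1,1\rangle\geq0$ for all $g$, part (a) shows that
$\pi^K$ is isometric on $\PP$. This is a case of Herz's principle.
\end{example}

\begin{lemma}\label{maximal}
Every negligible ideal is contained in a maximal negligible ideal. If $J$
is a maximal negligible ideal, then $A_K/J$ is non-zero and prime.
\end{lemma}
\pf If $J$ is the closure of the union of a chain of ideals $J_i$, then
$\|a+J\|=\inf_i\|a+J_i\|$. So the first statement follows from Zorn's
lemma. A negligible ideal is proper because $1\in\PP$.

Let $J$ be a maximal negligible ideal, and suppose that $J=I_1\cap I_2$
with $I_1\neq J\neq I_2$. There are $a_i\in\PP$ with
$\|a_i+I_i\|<\|a_i\|$. The elements $c_i=a_i^*a_i/\|a_i\|^2$ of $\PP$ are
positive operators of norm one, and $\|c_i+I_i\|\leq r$ for some $r<1$.
Since $A_K/J$ embeds in $A_K/I_1\oplus A_K/I_2$, we have
$$\|c_1^nc_2^n\|=\|c_1^nc_2^n+J\|\leq r^n.$$
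On the other hand,
$\|c_1^nc_2^n\|\geq\tau(c_1^nc_2^n)\geq\tau(c_1^n)\tau(c_2^n)$ by Lemma
\ref{cone}(c). The $n$-th root of the last expression tends to $1$, which
is a contradiction.
\gap

Until the end of the proof of Proposition \ref{space}, {\it we assume that
$J_0$ is a negligible ideal such that $A_K/J_0$ is of type I}. If $A_K$
itself is of type I, one can take $J_0=0$. Fix a maximal negligible ideal
$J\supseteq J_0$. By Lemmas \ref{maximal} and \ref{prime}, there is a
representation $\sigma$ of $A_K$ on a Hilbert space $\HH$ whose kernel is
$J$ and whose image contains the compact operators.

Let $\QQ$ be the norm closure of $\sigma(\PP)$. It is a convex cone that is
closed under products and adjoints. Since $\sigma$ is isometric on $\PP$,
Lemma \ref{cone}(a) gives
\begin{equation}\label{mono}
\|c\|\leq\|c+c'\|\qquad(c,c'\in\QQ).
\end{equation}

\begin{lemma}\label{rankone}
The cone $\QQ$ contains a projection of rank one. Every such projection
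$q$ satisfies $q\QQ q=[0,\infty)q$.
\end{lemma}
\pf The inverse image under $\sigma$ of the compact operators is an ideal
that properly contains $J$, so it is not negligible. Hence there is
$a\in\PP$ of norm one such that $\sigma(a)$ has essential norm less than
one. The powers of $\sigma(a^*a)$ then converge in norm to a non-zero
projection of finite rank, and this projection lies in $\QQ$.

Let $q$ be any non-zero projection in $\QQ$ of least possible rank. Take
$v\in q\QQ q$ with $\|v\|=1$. The powers of $v^*v$ converge to a non-zero
projection in $\QQ$ that lies under $q$, and hence equals $q$. So $v$ is a
unitary on the finite-dimensional space $q\HH$.

There are infinitely many $k\geq1$ with $\|v^k-q\|<1/2$, and a sum of $N$
of these powers has norm at least $N/2$. By (\ref{mono}), the sums
$v+v^2+\cdots+v^n$ are unbounded. Thus $v$ has a non-zero fixed vector.
The projection onto the fixed vectors is the limit of
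$(v+\cdots+v^n)/n$, so it lies in $\QQ$. It must equal $q$, which means
that $v=q$.

This proves that $q\QQ q=[0,\infty)q$. The closed span of $\QQ$ contains
the compact operators, so $q$ has rank one.
\gap

We can now construct the state on which the rest of the proof depends.

\begin{proposition}\label{state}
There are a unit vector $\xi\in\HH$, a constant $C\geq1$ and a positive
operator $\mu\in\PP$ of norm one with the following properties. Let $q$
be the projection onto $\mathbb{C}\xi$ and let
$\phi(a)=\langle\sigma(a)\xi,\xi\rangle$.
\par\noindent(a) $\sigma(\mu)\xi=\xi$, and
$\|\sigma(\mu)^n-q\|\leq2^{-n}$ for all $n\geq1$.
\par\noindent(b) $\phi$ is non-negative on $\PP$, and
$\|a\|\leq C\phi(a)$ for all $a\in\PP$.
\end{proposition}
\pf Let $q_0\in\QQ$ be a projection of rank one. Choose $a_0\in\PP$ with
$\|\sigma(a_0^*a_0)-q_0\|<1/3$. By the min-max principle,
$\sigma(a_0^*a_0)$ has a simple eigenvalue larger than $2/3$, and the rest
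of its spectrum lies in $[0,1/3]$. So (a) holds for
$\mu=a_0^*a_0/\|a_0\|^2$ and a unit eigenvector $\xi$. In particular
$q\in\QQ$. Since $q\sigma(a)q=\phi(a)q$, Lemma \ref{rankone} shows that
$\phi$ is non-negative on $\PP$.

By Lemma \ref{cone}(d), we can fix $n$ such that $\tau(\mu^n)>2^{-n}$. Put
$C=(\tau(\mu^n)-2^{-n})^{-1}$. For $a\in\PP$, the functional
$x\mapsto\phi(a^*xa)$ is non-negative on $\PP$. Lemma \ref{cone}(c) and
part (a) give
$$\tau(\mu^n)\,\phi(a^*a)\leq\phi(a^*\mu^na)
\leq\phi(a)^2+2^{-n}\phi(a^*a).$$
Therefore
\begin{equation}\label{square}
\phi(a^*a)\leq C\phi(a)^2\qquad(a\in\PP).
\end{equation}
Let $c=a^*a$, and apply (\ref{square}) successively to
$c,c^2,c^4,\dots$. Using Lemma \ref{cone}(c) once more, we obtain
$$C\tau(c^{2^k})\leq C\phi(c^{2^k})\leq(C\phi(c))^{2^k}.$$
Taking $2^k$-th roots yields $\|c\|\leq C\phi(c)$. Hence
$\|a\|^2\leq C\phi(a^*a)\leq C^2\phi(a)^2$.

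\section{Construction of the amenable subgroup}

We keep the notation of Proposition \ref{state}, and we regard $\phi$ as a
function on $G$ by setting $\phi(g)=\phi(b_g)$. This function is
$K$-invariant on both sides and $\phi(e)=1$. It is strictly positive,
since $0<\|b_g\|\leq C\phi(g)$.
\gap

For a function $F$ on $G$, let $(\alpha_gF)(x)=F(g^{-1}x)$. Let $\UU$ be
the $C^*$-algebra of bounded functions $F$ such that
$\|\alpha_gF-F\|_\infty\to0$ as $g\to e$. Let $\UU^K$ be the subalgebra of
left $K$-invariant functions. We put
$$h_g(x)=\frac{\phi(g^{-1}x)}{\phi(x)},\qquad
\theta_gF=h_g\cdot\alpha_gF .$$
Thus $\theta$ is the conjugate of $\alpha$ by multiplication with $\phi$,
and it is an action of $G$ on the space of all functions. Note that
$$\theta_g1=h_g,\qquad \theta_k=\alpha_k,\qquad
h_{kgk'}=\alpha_kh_g\qquad(g\in G;\ k,k'\in K).$$
For $a\in\PP$ and a left $K$-invariant function $F$, we write
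$\theta(a)F=\int\theta_gF\,da(g)$. This is a finite linear combination of
functions $\theta_gF$. Finally, for $\eta\in\HH$ we define
$$(W\eta)(x)=\frac{\langle\eta,\sigma(b_x)\xi\rangle}{\phi(x)}
\qquad(x\in G).$$

\begin{lemma}\label{W}
(a) $W$ is a linear map from $\HH$ to $\UU^K$ of norm at most $C$, and
$W\xi=1$.
\par\noindent(b) $\theta(a)W\eta=W\sigma(a)\eta$ for all $a\in\PP$ and
$\eta\in\HH$.
\par\noindent(c) $h_g$ is an invertible element of $\UU$. In particular,
$\theta_g$ preserves $\UU$.
\end{lemma}
\pf Part (a) follows from $\|b_x\|\leq C\phi(x)$. For (b), note that
$\int b_{g^{-1}x}\,da(g)=a^*b_x$. So
$$(\theta(a)W\eta)(x)
=\int\frac{\langle\eta,\sigma(b_{g^{-1}x})\xi\rangle}{\phi(x)}\,da(g)
=\frac{\langle\eta,\sigma(a^*b_x)\xi\rangle}{\phi(x)}
=(W\sigma(a)\eta)(x).$$
In particular,
\begin{equation}\label{average}
\int_K\alpha_kh_g\,dk=\theta(b_g)1=W\sigma(b_g)\xi ,
\end{equation}
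and this function is bounded. The positive function $h_g$ is left
invariant under the open subgroup $L=K\cap gKg^{-1}$. It is thus at most
$[K:L]$ times the function (\ref{average}), and it belongs to $\UU$. Its
inverse is $\alpha_gh_{g^{-1}}$, which also belongs to $\UU$.
\gap

The infinite measure $\phi(x)^2dx$ makes $\theta$ unitary. We now find a
mean with the same property. The idea is that a non-negative function on
which $\mu$ almost attains its norm must be locally proportional to
$\phi$. The support of $\mu$ need not generate $G$, and the exponential
rate in Proposition \ref{state}(a) is what allows us to reach every group
element.

\begin{proposition}\label{mean}
There is a state $m$ on $\UU$ such that
$$m(\theta_gF\cdot\theta_gF')=m(FF')\qquad(g\in G;\ F,F'\in\UU).$$
\end{proposition}
\pf For a non-negative, compactly supported, left $K$-invariant unit
vector $\zeta\in L^2(G)$, put
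$$D_\zeta(g)=\int_G|h_g\zeta-\lambda_g\zeta|^2\,h_g^{-1}\,dx .$$
Expanding the square and using the left invariance of Haar measure, we get
$$D_\zeta(g)=\int_G(h_g+h_{g^{-1}})\,\zeta^2\,dx
-2\langle\lambda_g\zeta,\zeta\rangle .$$
This shows that $D_\zeta$ is $K$-invariant on both sides. It also shows
that, for a self-adjoint $a\in\PP$,
\begin{equation}\label{dirichlet}
\frac12\int D_\zeta(g)\,da(g)
=\int_G(\theta(a)1)\,\zeta^2\,dx-\langle a\zeta,\zeta\rangle .
\end{equation}

Let $E$ be a non-empty finite symmetric subset of $G$. Put
$$b=\sum_{g\in E}b_g,\qquad a_n=\mu^nb\mu^n,\qquad
\varepsilon_n=2\|b\|\,2^{-n}.$$
The element $a_n\in\PP$ is self-adjoint. By Proposition \ref{state}(a), we
have $\phi(a_n)=\phi(b)$ and $\|\sigma(a_n)-\phi(b)q\|\leq\varepsilon_n$.
The first relation gives $\|a_n\|\geq\phi(b)$. So, by Lemma \ref{cone}(b),
there is a vector $\zeta_n$ as above with
$$\langle a_n\zeta_n,\zeta_n\rangle\geq\phi(b)-\varepsilon_n .$$
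The second relation and Lemma \ref{W} give
$$\theta(a_n)1=W\sigma(a_n)\xi\leq\phi(b)+C\varepsilon_n .$$
Hence the right hand side of (\ref{dirichlet}), for $a_n$ and $\zeta_n$, is
at most $(C+1)\varepsilon_n$. By Lemma \ref{cone}(c), the element
$a_n-\tau(\mu^n)^2b$ lies in $\PP$. As $D_{\zeta_n}\geq0$, it follows that
$$D_{\zeta_n}(g)\leq\frac{2(C+1)\varepsilon_n}{\tau(\mu^n)^2}
\qquad(g\in E).$$
This bound tends to zero, because $\tau(\mu^n)^{1/n}\to1$. Since $h_g$ is
bounded, we conclude that $\|h_g\zeta_n-\lambda_g\zeta_n\|_2\to0$ for every
$g\in E$.

Letting $E$ vary, we obtain a net of non-negative unit vectors $\zeta_i$
such that $\|h_g\zeta_i-\lambda_g\zeta_i\|_2\to0$ for all $g\in G$. After
passing to a subnet, we may assume that $m(F)=\lim_i\int F\zeta_i^2\,dx$
exists for all $F\in\UU$. Then
$$m(h_g^2\,\alpha_gF)=\lim_i\int_G\alpha_gF\cdot(\lambda_g\zeta_i)^2\,dx
=m(F),$$
which is the required identity.
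\gap

Let $\Sigma$ be the set of unital positive linear maps $S:\UU\to\UU$ that
satisfy the following two conditions.
\begin{enumerate}
\item[i.] $S\theta_g=\theta_gS$ for all $g\in G$.
\item[ii.] For every $F\in\UU^K$ there is $\eta\in\HH$ with $SF=W\eta$ and
$\|\eta\|\leq C\|F\|_\infty$.
\end{enumerate}

\begin{lemma}\label{idempotent}
The set $\Sigma$ contains an idempotent.
\end{lemma}
\pf We start with an observation. Let $S$ be a unital positive map from
$\UU$ to the bounded functions on $G$ that satisfies (i). Then $S$ is
contractive and commutes with $\alpha_k$ for $k\in K$. So
$\|\alpha_kSF-SF\|_\infty\leq\|\alpha_kF-F\|_\infty$, and $S$ automatically
takes its values in $\UU$.

Next, we show that $\Sigma$ contains the map $T$ defined by
$$(TF)(x)=\frac{m(Fh_x)}{\phi(x)} .$$
This map is positive. Since $h_x=\theta_gh_{g^{-1}x}$, Proposition
\ref{mean} gives $m(\theta_gF\cdot h_x)=m(Fh_{g^{-1}x})$, and so $T$
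satisfies (i). The same proposition shows that $m$ is invariant under
$\alpha_k$ for $k\in K$. By (\ref{average}),
\begin{equation}\label{poisson}
m(Fh_x)=m(F\cdot W\sigma(b_x)\xi)\qquad(F\in\UU^K).
\end{equation}

The measure $\mu$ is symmetric and $\theta(\mu)1=W\sigma(\mu)\xi=1$. So,
for $F\in\UU^K$, Proposition \ref{mean} gives
$m(\theta(\mu)F)=m(F\cdot\theta(\mu)1)=m(F)$. By Lemma \ref{W}(b),
$$m(W\eta)=\lim_nm(W\sigma(\mu)^n\eta)=m(Wq\eta)=\langle\eta,\xi\rangle
\qquad(\eta\in\HH).$$
Taking $F=1$ in (\ref{poisson}), we now get $m(h_x)=\phi(x)$. Thus $T$ is
unital, and it maps $\UU$ into $\UU$.

Given $F\in\UU^K$, there is $\eta_F\in\HH$ with
$\|\eta_F\|\leq C\|F\|_\infty$ such that
$m(F\cdot\overline{W\eta})=\langle\eta_F,\eta\rangle$ for all $\eta\in\HH$.
The function $W\sigma(b_x)\xi$ is real by (\ref{average}). So
(\ref{poisson}) says that $TF=W\eta_F$. This proves that $T\in\Sigma$.

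Every element of $\Sigma$ is contractive and preserves $\UU^K$. Hence
$\Sigma$ is closed under composition. Give $\Sigma$ the weakest topology
for which all the functions $S\mapsto(SF)(x)$ are continuous. Condition (i)
passes to limits in this topology, and so does condition (ii), because
closed balls in $\HH$ are weakly compact. By Tychonoff's theorem and our
first observation, $\Sigma$ is a compact Hausdorff space. For each
$S'\in\Sigma$, the map $S\mapsto SS'$ is continuous. By Ellis's lemma
\cite[Lemma 1]{El}, a non-empty compact semigroup with this continuity
property contains an idempotent.
\gap

An element of $\Sigma$ commutes with the twisted action $\theta$, whereas
we need equivariance for $\alpha$. Idempotence allows us to remove the
twist.

\begin{proposition}\label{space}
There is a compact $G$-space $Z$ with an equivariant unital positive map
from $(\UU,\alpha)$ to $C(Z)$, such that the number of $K$-orbits in $Z$
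is finite and at most $\dim\HH$.
\end{proposition}
\pf Let $\Psi\in\Sigma$ be an idempotent and let $\VV=\Psi(\UU)$. As $\UU$
is commutative, $\Psi$ is completely positive. By the theorem of Choi and
Effros \cite[Theorem 3.1]{CE} and its proof, $\VV$ is a commutative
$C^*$-algebra for the product $v\circ w=\Psi(vw)$, with the norm, unit and
order inherited from $\UU$. Moreover,
\begin{equation}\label{ce}
\Psi(vF)=v\circ\Psi(F)\qquad(v\in\VV;\ F\in\UU).
\end{equation}
Write $\VV=C(Z)$.

We have $\Psi h_g=\Psi\theta_g1=\theta_g1=h_g$, so $h_g\in\VV$. Since $h_g$
dominates a positive constant, it is invertible in $(\VV,\circ)$. Now
$\Psi\theta_g=\Psi\theta_g\Psi$, and by (\ref{ce}) this identity reads
$$h_g\circ\Psi(\alpha_gF)=h_g\circ\Psi(\alpha_g\Psi F)\qquad(F\in\UU).$$
Cancelling $h_g$, we get $\Psi\alpha_g=\Psi\alpha_g\Psi$. Consequently, the
maps $\beta_g=\Psi\alpha_g|_{\VV}$ satisfy $\beta_g\Psi=\Psi\alpha_g$, and
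they form an action of $G$ on $\VV$. Each $\beta_g$ is unital and positive
with a positive inverse, so it is an automorphism of $C(Z)$. The action is
continuous, since
$\|\beta_gv-v\|_\infty\leq\|\alpha_gv-v\|_\infty$. Thus $Z$ is a compact
$G$-space and $\Psi$ is equivariant.

For $k\in K$, the map $\Psi$ commutes with $\alpha_k$, so
$\beta_k=\alpha_k|_{\VV}$. Therefore $C(K\backslash Z)=\VV\cap\UU^K$. By
condition (ii), the unit ball of this Banach space is contained in the
image under $W$ of a closed ball of $\HH$. That image is weakly compact, so
$C(K\backslash Z)$ is reflexive. This forces $K\backslash Z$ to be finite.
Its cardinality is the dimension of a subspace of $W(\HH)$, and so is at
most $\dim\HH$.
\gap

We are now ready for the main results of the paper.

\begin{theorem}\label{td}
Let $G$ be a totally disconnected locally compact group and let $K$ be a
compact open subgroup. The following are equivalent.
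\begin{enumerate}
\item[i.] $G$ has an amenable cocompact subgroup.
\item[ii.] $A_K$ has a finite-dimensional representation that is isometric
on $\PP$.
\item[iii.] $A_K$ has a negligible ideal $J_0$ such that $A_K/J_0$ is of
type I.
\end{enumerate}
If they hold, then $\partial G\cong G/P$ for an amenable cocompact
subgroup $P$, and the number of $K$-orbits in $\partial G$ is the least
dimension of a representation as in (ii).
\end{theorem}
\pf Example \ref{herz}(b) shows that (i) implies (ii), and it is clear that
(ii) implies (iii). Assume (iii), and let $Z$ be as in Proposition
\ref{space}. Fix a point $y\in\partial G$. Sending $f$ to the function
$x\mapsto f(xy)$ defines an equivariant unital $*$-homomorphism from
$C(\partial G)$ to $(\UU,\alpha)$. Composing it with the map of Proposition
\ref{space} and dualising, we obtain a $G$-map $Z\to\Prob(\partial G)$. By
Lemma \ref{boundary}, $\partial G\cong G/P$ with $P$ amenable and
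cocompact, and the number $n$ of $K$-orbits in $\partial G$ is at most
$\dim\HH$. In particular, (i) holds.

If $\rho$ is a representation as in (ii), we may take $J_0=\ker\rho$. Then
$\sigma$ is an irreducible representation of the finite-dimensional algebra
$\rho(A_K)$, so it is contained in $\rho$. Hence
$n\leq\dim\HH\leq\dim\rho$. The value $n$ is attained in Example
\ref{herz}(b).

\begin{remark}
\rm Suppose that every irreducible representation of $A_K$ has dimension at
most $d$. Then $A_K$ is of type I and $\dim\HH\leq d$, so $G$ is the union
of at most $d$ double cosets $KgP$. For $d=1$ this says that $G=KP$
whenever $(G,K)$ is a Gelfand pair, which is Monod's theorem \cite{Mo} in
the case where $K$ is open.
\end{remark}

\begin{theorem}\label{main}
Let $G$ be a locally compact group such that $C^*_r(G)$ is of type I. Then
$G$ has a closed amenable subgroup $P$ such that $G/P$ is compact. In
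particular, this holds for every locally compact group of type I.
\end{theorem}
\pf Let $R$ be the largest amenable normal subgroup of $G$. By
\cite[Theorem 3.3.3]{BM}, the group $G/R$ has an open subgroup of finite
index of the form $S\times D$. Here $S$ is a connected semisimple Lie group
with trivial centre, possibly trivial, and $D$ is totally disconnected.

Since $R$ is amenable, $C^*_r(G/R)$ is a quotient of $C^*_r(G)$. Since
$S\times D$ is open, $C^*_r(S)\otimes C^*_r(D)$ is a subalgebra of
$C^*_r(G/R)$, and so it is of type I. If $x$ is a non-zero positive element
of $C^*_r(S)$, then $C^*_r(D)$ is a quotient of the subalgebra
$C^*(x)\otimes C^*_r(D)$. Hence $C^*_r(D)$ is of type I.

By van Dantzig's theorem, $D$ has a compact open subgroup. The associated
Hecke algebra is a corner of $C^*_r(D)$, so condition (iii) of Theorem
\ref{td} holds for $D$ with $J_0=0$. Thus $D$ has an amenable cocompact
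subgroup $P_D$. The solvable factor $P_S$ of an Iwasawa decomposition of
$S$ is amenable and cocompact in $S$. So $P_S\times P_D$ is amenable and
cocompact in $G/R$, and we can take $P$ to be its inverse image in $G$.

\section{Two applications}

\noindent{\em I. Semi-direct product bundles and the approximation
property.}
\gap

Let $\gamma$ be an action of $G$ on a $C^*$-algebra $A$. According to
\cite[3.6 and 4.1]{EN}, it has the {\it positive $1$-approximation
property} if there is a net $(\xi_i)$ in $C_c(G,A)$ with
$\|\int\xi_i(r)^*\xi_i(r)\,dr\|\leq1$ such that
$$\int_G\xi_i(r)^*\,a\,\gamma_t(\xi_i(t^{-1}r))\,dr\longrightarrow a$$
uniformly for $(t,a)$ in the graph of any function in $C_c(G,A)$. The
property is {\it strong} if the convergence is uniform for $t$ in a compact
set and $\|a\|\leq1$. The trivial action of a type I group on $\mathbb{C}$
need not have this property. Theorem \ref{main} shows that it is enough to
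replace the point by a compact homogeneous space.

\begin{corollary}\label{ap}
Suppose that $C^*_r(G)$ is of type I.
\par\noindent(a) $G$ has a transitive action on a compact space $X$ such
that the action on $C(X)$ has the strong positive $1$-approximation
property.
\par\noindent(b) $G$ is exact.
\par\noindent(c) For every action of $G$ on a $C^*$-algebra $A$, the
diagonal action on $A\otimes C(X)$ has the positive $1$-approximation
property. If $A$ is nuclear, then $(A\otimes C(X))\rtimes G$ is a nuclear
$C^*$-algebra that contains $A\rtimes_rG$.
\end{corollary}
\pf Let $X=G/P$, with $P$ as in Theorem \ref{main}. Since $P$ is amenable,
the action on $X$ is topologically amenable \cite[\S2]{AD}. By
\cite[Proposition 2.5]{AD}, there is a net $(\xi_i)$ in $C_c(G,C(X))$ with
$\int|\xi_i(r)|^2dr\leq1$ for which the convergence above holds with $a=1$,
uniformly for $t$ in compact sets. As $C(X)$ is commutative, this gives
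(a). Part (b) follows from \cite[Theorem 7.2]{AD}, which says that a group
with an amenable action on a compact space is exact.

If $(u_j)$ is an approximate unit of $A$, then the functions
$r\mapsto u_j\otimes\xi_i(r)$ prove the first statement of (c). By
\cite[Theorem 4.4]{EN}, when $A$ is nuclear the crossed product of
$A\otimes C(X)$ is nuclear and equals the reduced one. The latter contains
$A\rtimes_rG$.
\gap

The conclusion of Theorem \ref{main} also holds under a weaker hypothesis
on a semi-direct product bundle.

\begin{corollary}
Let a second countable locally compact group $G$ act on a non-empty compact
metrisable space $Y$. If $C(Y)\rtimes G$ is of type I, then $G$ has an
amenable cocompact subgroup.
\end{corollary}
\pf By Gootman's theorem \cite[Theorem 3.3]{Go}, the orbit space is $T_0$
and all the stabilisers are of type I. A minimal closed invariant subset of
$Y$ is therefore a single orbit. By Baire's theorem, this orbit is
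homeomorphic to $G/H$, where $H$ is a stabiliser. So $H$ is cocompact and
of type I, and we apply Theorem \ref{main} to $H$.
\gap

The next two examples show that the most obvious extensions of Theorem
\ref{main} are false.

\begin{example}
\rm (a) {\it Nuclearity is not enough.} Let $\ell$ be a prime. Let $I$ be
the group of matrices in $SL_2(\mathbb{Z}_\ell)$ that are upper triangular
modulo $\ell$. Let $G$ be the group of sequences in
$SL_2(\mathbb{Q}_\ell)$ with all but finitely many terms in $I$,
topologised so that $K=I^{\mathbb{N}}$ is compact and open. Then $G$ is the
increasing union of the open subgroups
$SL_2(\mathbb{Q}_\ell)^n\times\prod_{i>n}I$. These are of type I, so
$C^*(G)$ is nuclear. The space
$\mathbb{P}^1(\mathbb{Q}_\ell)^{\mathbb{N}}$ is a boundary of $G$, because
$\mathbb{P}^1(\mathbb{Q}_\ell)^n$ is a boundary of
$SL_2(\mathbb{Q}_\ell)^n$ for every $n$. As $I$ has two orbits on the
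projective line, $K$ has infinitely many orbits on this boundary, and hence
on $\partial G$. By Theorem \ref{td}, $G$ has no amenable cocompact
subgroup.
\par\noindent
(b) {\it The line bundle has to be trivial.} By \cite{Ma}, a non-abelian
free group $\Gamma$ acts freely and properly on $\mathbb{R}^3$ by affine
maps. Extend this to a linear action on $\mathbb{R}^4$ that preserves the
last coordinate, with $\mathbb{R}^3$ as the hyperplane $x_4=1$. Let $E$ be
the semi-direct product of the dual group of $\mathbb{R}^4$ by $\Gamma$.
The last coordinate spans a central subgroup $N\cong\mathbb{R}$ of $E$, and
the character $t\mapsto e^{it}$ of $N$ defines a $C^*$-algebraic line
bundle over $G=E/N\cong\mathbb{R}^3\rtimes\Gamma$. Its cross-sectional
algebra is the quotient of $C^*(E)=C_0(\mathbb{R}^4)\rtimes\Gamma$ that
corresponds to the hyperplane. This quotient is
$C_0(\mathbb{R}^3)\rtimes\Gamma$, which is of type I because the action is
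free and proper. But $G$ has no amenable cocompact subgroup, since such a
subgroup would map onto an amenable subgroup of finite index in $\Gamma$.
\end{example}

\noindent{\em II. Boundary representations and hyperbolic groups.}
\gap

The last statement of Theorem \ref{td} has a consequence for groups that
need not be of type I. It may be compared with the conjecture of Bader and
Muchnik \cite{BaM} on the irreducibility of boundary representations.

\begin{corollary}
Let $G$ be a totally disconnected locally compact group with an amenable
cocompact subgroup. Then the quasi-regular representation $\pi$ of $G$ on
the homogeneous space $\partial G$ is irreducible.
\end{corollary}
\pf Let $K$ be any compact open subgroup. By Example \ref{herz}(b), the
representation $\pi^K$ of $A_K$ is isometric on $\PP$, and its dimension is
the number of $K$-orbits in $\partial G$. The proof of Theorem \ref{td},
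with $\rho=\pi^K$, gives an irreducible subrepresentation $\sigma$ whose
dimension is at least this number. So $\pi^K$ is irreducible. If $\pi$ were
the sum of two non-zero subrepresentations, then both would have non-zero
$K$-fixed vectors for a small enough $K$, and $\pi^K$ would be reducible.
\gap

Finally, we can drop the assumptions on lattices and on unimodularity from
the results of \cite{CKM} and \cite{MG} on hyperbolic groups.

\begin{corollary}
Let $G$ be a non-amenable hyperbolic locally compact group such that
$C^*_r(G)$ is of type I. Then $G$ has a compact normal subgroup $N$ for
which one of the following holds.
\begin{enumerate}
\item[i.] $G/N$ is an open subgroup of the isometry group of a rank one
symmetric space of non-compact type.
\item[ii.] $G/N$ acts continuously, faithfully and properly on a locally
finite tree, and the action on the set of ends is $2$-transitive.
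\end{enumerate}
\end{corollary}
\pf By \cite[Theorem D]{CCMT}, this alternative holds for every
non-amenable hyperbolic locally compact group that has an amenable
cocompact subgroup. Theorem \ref{main} provides such a subgroup.

\end{document}
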